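\documentclass[12pt]{iopart}
\usepackage{iopams}
\newcommand{\be}{\begin{eqnarray}}
\newcommand{\ee}{\end{eqnarray}}

\begin{document}
\eqnobysec

\title{Dynamic scaling in two-dimensional curvature driven coarsening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves the dynamic scaling hypothesis for sharp domain walls that move by curvature in the plane, starting from the infinite temperature Ising state on the triangular lattice or from the critical one on the square lattice. The whole rescaled pattern converges to an isotropic, self-similar process. All multi-point and multi-time correlations scale, the wall density is asymptotic to a constant times $t^{-1/2}$, and the scaling function obeys Porod's law.
\end{abstract}

\section{Introduction}

A system quenched into a phase with two equivalent ordered states breaks into domains, which then grow. Pictures taken at two late times are statistically alike once distances are measured in units of a single length $R(t)$. This is the {\it dynamic scaling hypothesis}, on which most of the theory of coarsening rests~\cite{Bray}. As Cugliandolo's review~\cite{Review} explains, the solvable cases are one-dimensional or of mean-field type. Elsewhere, correlation functions are computed with approximations such as that of Ohta, Jasnow and Kawasaki~\cite{OJK}.

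The closest exact result in $d=2$ is due to Arenzon, Bray, Cugliandolo and Sicilia~\cite{ABCS,SABC}. Under {\it curvature driven} dynamics every closed wall loses area at the same rate $\lambda$. Together with the Cardy-Ziff law for the initial state~\cite{CZ}, this gives a density of hull-enclosed areas proportional to $(A+\lambda t)^{-2}$. Scaling is thus demonstrated for an observable with a closed equation of motion. The argument does not follow the shapes or the positions of the walls, so it gives neither the correlations nor the energy. Domain areas and perimeters were treated in~\cite{SABC} with further approximations.

On the mathematical side, the method of Kohn and Otto~\cite{KO} yields one-sided, time-averaged bounds on coarsening rates. Anisotropic motion by curvature has been derived for a single zero-temperature Ising droplet~\cite{LST}. Hairer, L\^e and Rosati~\cite{HLR} showed that the Ginzburg-Landau equation with weak random initial data produces random walls that move by curvature, but they did not obtain the late-time statistics of these walls. I know of no earlier proof of scaling for the full pattern.

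There is a simple reason to expect it. Critical walls have a scale invariant continuum limit~\cite{CN,BH}, and motion by curvature has no intrinsic length. However, the limiting walls have infinite length and, for percolation, they touch themselves and each other. One must show that the motion forgets the microscopic details, that walls do not collapse onto one another, and that the large fractal walls do not dominate the energy. Lauer~\cite{Lauer} proved that a Jordan curve of zero measure becomes smooth at once, and asked to what extent limits of Jordan curves, which may touch themselves, can be evolved by approximation.

I will settle these points for the walls at hand. After defining the model and stating the result, I derive deterministic estimates for one rough wall. I then bound the roughness of the initial state, and combine the two.

\section{Models}
\label{sec:models}

\paragraph{Initial states.}

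Spins $\sigma=\pm1$ live on the cells, of unit side, of a regular tiling of the plane. There are two cases:
\begin{itemize}
\item[-] $T_0=\infty$: independent unbiased spins on hexagons, {\it i.e.} critical site percolation on the triangular lattice.
\item[-] $T_0=T_c$: the critical nearest-neighbour Ising model on squares. Where four cells meet, the north-east and south-west ones count as neighbours in the definition of the domains.
\end{itemize}
The tiling is given a uniform random shift, so that the law is translation invariant. All domains are finite. Their corners are slightly rounded, in a fixed local way, and the {\it walls} are then disjoint smooth Jordan curves of diameter larger than one.

I write $B(x,r)$ for a disc and $B_r=B(0,r)$. The sign $\lesssim$ denotes an inequality up to a constant independent of all scales. The distance $d(\gamma,\gamma')$ between two closed curves is the infimum of $\max_\theta|\gamma(\theta)-\gamma'(\theta)|$ over their parametrisations. Both states are symmetric under spin reversal and have the following known properties.
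\begin{itemize}
\item[(a)] {\it Monotonicity.} The conditional law of the spins in a finite region depends only on the adjacent spins, increases stochastically with them, and satisfies the FKG inequality.
\item[(b)] {\it Crossings.} A rectangle of large height $h$ and length at most $20h$ is crossed lengthwise by a path of edge-adjacent $+$ cells with probability at least $c_0>0$, whatever the spins at distance larger than $h$ from it. See~\cite{Werner} for $T_0=\infty$ and~\cite{DHN,CDH} for $T_0=T_c$.
\item[(c)] {\it Continuum limit.} In a disc with $+$ boundary conditions and mesh $\delta\to0$, the family of walls converges in law, for the Hausdorff distance induced by $d$, to a rotation invariant family of continuous loops. This is the nested conformal loop ensemble CLE$_6$ for $T_0=\infty$~\cite{CN} and CLE$_3$ for $T_0=T_c$, where the convention at the corners does not affect the limit~\cite{BH}.
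\end{itemize}

Applying (a) and (b) in concentric annuli gives an exponent $0<\alpha\le1$ such that, for $1\le r<r'$ and any spins outside $B_{r'}$,
\be
P(\mbox{no $+$ circuit surrounds $B_r$ inside $B_{r'}$})\lesssim (r/r')^\alpha .
\label{eq:circuit}
\ee
No wall crosses such a circuit, so (\ref{eq:circuit}) also bounds the probability that a wall crosses the annulus. It bounds as well the change, in total variation, of the law in $B_r$ when the spins outside $B_{r'}$ are modified. Indeed, in the usual monotone coupling with $+$ boundary conditions, the two samples agree inside the outermost $+$ circuit of the lower one. I call this property {\it mixing}.

Let $\Gamma^\delta$ be the family of initial walls in the plane, multiplied by $\delta$. By (\ref{eq:circuit}) and mixing, (c) extends to the plane, compactified as in~\cite{CN}. Thus $\Gamma^\delta$ converges in law to a countable family $\Gamma$ of bounded loops (loops reduced to a point are ignored). Its law is invariant under translations and rotations and, being a limit for $\delta\to0$, under dilations.

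\paragraph{Dynamics.}

As in~\cite{ABCS}, each wall follows the Allen-Cahn law~\cite{AC}. In units such that $\lambda=2\pi$, and with $s$ the arc length, this is
\be
\partial_tX=\partial_s^2X .
\label{eq:flow}
\ee
I use the standard theory of this equation~\cite{GH,Grayson,Angenent}. A smooth Jordan curve $\gamma$ enclosing an area $A$ evolves into smooth Jordan curves $\gamma_t$ and disappears at $t=A/2\pi$. Until then it depends continuously on the initial curve in the smooth topology. Its area, length $L$ and curvature $\kappa$ obey
\be
\dot A=-2\pi,\qquad \dot L=-J\equiv-\oint\kappa^2ds,\qquad \partial_t\kappa=\partial_s^2\kappa+\kappa^3 .
\label{eq:basic}
\ee
A bound on $\kappa$ during a time interval bounds all its derivatives in the second half of that interval. Disjoint curves stay disjoint.

Let $\chi_\gamma(x,t)$ be one if $\gamma_t$ encloses $x$ and zero otherwise. Comparison with a shrinking circle gives {\it locality}: a point at distance larger than $\sqrt{2t}$ from $\gamma$ is not visited up to time $t$. The order parameter is therefore well defined by
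\be
\sigma(x,t)=\sigma(x,0)\prod_\gamma(-1)^{\chi_\gamma(x,t)-\chi_\gamma(x,0)} .
\label{eq:spin}
\ee

\section{Dynamic scaling}

\paragraph{Theorem.}
{\it The following statements hold for each of the two initial states.}
\begin{itemize}
\item[(i)] {\it There is a random evolving pattern $\Gamma_t$, $t>0$, such that the walls at times $b^2t_1,\dots,b^2t_n$, shrunk by the factor $b$, converge jointly in law to $\Gamma_{t_1},\dots,\Gamma_{t_n}$ as $b\to\infty$. For each $t>0$, $\Gamma_t$ is almost surely a locally finite family of disjoint smooth Jordan curves, which move by} (\ref{eq:flow}). {\it The law of the process is invariant under translations, rotations and $(x,t)\mapsto(bx,b^2t)$.}

\item[(ii)] {\it All correlations $\langle\prod_{i=1}^n\sigma(bx_i,b^2t_i)\rangle$ with $t_i>0$ converge as $b\to\infty$. In particular, for $t\to\infty$ at fixed $x/\sqrt t$ and $t/t_w$,}
\be
\langle\sigma(0,t)\sigma(x,t)\rangle\to f(|x|/\sqrt t),\qquad
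\langle\sigma(0,t)\sigma(0,t_w)\rangle\to g(t/t_w).
\ee
{\it The area and the perimeter of the domain containing the origin, divided by $t$ and $\sqrt t$ respectively, have a limiting joint law.}

\item[(iii)] {\it The mean wall length per unit area, $\ell(t)$, satisfies}
\be
\lim_{t\to\infty}\sqrt t\;\ell(t)=\rho,\qquad 0<\rho<\infty .
\ee

\item[(iv)] {\it The functions $f$ and $g$ vanish at infinity and, with the same $\rho$,}
\be
f(r)=1-\frac{4\rho}{\pi}\,r+o(r)\qquad (r\to0).
\label{eq:porod}
\ee
\end{itemize}

The convergence of patterns in (i) has the following meaning. The walls that visit a bounded region can eventually be paired one-to-one with limiting walls, and each converges as a whole curve with all its derivatives.

\section{Rough walls}
\label{sec:rough}

This section is deterministic. Fix $1<p<2$. I measure the {\it roughness} of a closed curve by its $p$-variation,
\be
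V(\gamma)=\sup\sum_i|X_{i+1}-X_i|^p ,
\ee
where the supremum runs over the closed polygons whose vertices $X_i$ lie on $\gamma$ in cyclic order. Clearly $V\ge({\rm diam}\,\gamma)^p$. Curves are smooth Jordan curves unless otherwise stated.

\paragraph{Decay of the roughness.}
{\it $V(\gamma_t)$ is non-increasing in $t$.}

The proof is a many-point maximum principle, in the spirit of Huisken's two-point method~\cite{Huisken}. Let $M_n(t)$ be the maximum of $F=\sum_i|X_{i+1}-X_i|^p$ over $n$ cyclically ordered points, repetitions allowed. Take a maximiser and delete the repetitions. The remaining points still maximise $F$, now as a function of fewer variables.

As a function of one vertex $X_i$ in the plane, $F$ is convex, and it is smooth near the maximiser. Its restriction to the curve has a local maximum there. With $T_i$ the unit tangent,
\be
0\ge\partial_{s_i}^2F=\nabla_iF\cdot\partial_s^2X_i+\nabla_i^2F(T_i,T_i)\ge\nabla_iF\cdot\partial_tX_i .
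\ee
Summing over $i$ gives $\partial_tF\le0$ at every maximiser. The locally Lipschitz function $M_n$ is therefore non-increasing, and so is $V=\sup_nM_n$.

\paragraph{Length.}
{\it With $\beta=(p-1)/2$, and whatever the initial length,}
\be
L(\gamma_t)\le16\,V(\gamma)\,t^{-\beta}.
\label{eq:length}
\ee

Cut $\gamma_t$ into $n=\lceil\sqrt{2JL}\,\rceil$ arcs of length $h=L/n$. Since $JL\ge4\pi^2$, one has $n\le2\sqrt{JL}$. At most $Jh\le n/2$ arcs have $\int\kappa^2ds>1/h$. On each of the others the tangent turns by at most one radian, by the Cauchy-Schwarz inequality, and the chord is at least $h/2$. Hence
\be
V(\gamma)\ge V(\gamma_t)\ge\frac n2\left(\frac{L}{2n}\right)^p\ge4^{-p}L^{1+\beta}J^{-\beta}.
\ee
With $\dot L=-J$ this reads $\frac{d}{dt}L^{-1/\beta}\ge\beta^{-1}[4^pV(\gamma)]^{-1/\beta}$. Integration gives (\ref{eq:length}).

\paragraph{Swept area.}
{\it Let $H(u,\theta)$, $0\le u\le1$, be a smooth homotopy from $\gamma$ to $\gamma'$ through arbitrary closed curves. Then, for all $t\ge0$,}
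\be
\Delta(t)\equiv\int|\chi_\gamma(x,t)-\chi_{\gamma'}(x,t)|\,d^2x\le{\cal A}(H)\equiv\int|\partial_uH\times\partial_\theta H|\,du\,d\theta .
\label{eq:swept}
\ee

This area comparison is due to Altschuler and Grayson~\cite{AG} and, for homotopies, to Zhang {\it et al.}~\cite{ZOKA}. I recall the argument in the form needed here. Lift the intermediate curves to the periodic space curves $Y=(H(u,\theta),\eta\theta)$, $\eta>0$, and evolve them by $\partial_tY=\partial_s^2Y\equiv k$. Periodic curves whose tangent has a positive vertical component remain smooth for all times~\cite{AG}.

The part $U$ of $\partial_uY$ normal to the curve solves the linearised equation
\be
\nabla_tU=\nabla_s^2U+(U\cdot k)\,k ,
\ee
where $\nabla$ denotes the derivative projected on the normal plane. It follows that $w=(|U|^2+\epsilon^2)^{1/2}$ obeys $\partial_tw\le\partial_s^2w+|k|^2w$. As $\partial_t\,ds=-|k|^2ds$, the integral of $w$ over one period does not increase. Letting $\epsilon\to0$, neither does the area $\int du\int|U|\,ds$ of one period of the surface. Initially this area is ${\cal A}(H)+O(\eta)$.

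Project the surface onto the plane, which can only reduce its area. Almost every point is covered at least $|W_1-W_0|$ times, where $W_0$ and $W_1$ are the winding numbers of the two projected end curves. Parametrised by the height, these curves solve $\partial_tX=\partial_\theta^2X/(\eta^2+|\partial_\theta X|^2)$. At $\eta=0$ this strictly parabolic system is (\ref{eq:flow}) up to reparametrisation. The end curves thus tend to $\gamma_t$ and $\gamma'_t$ as $\eta\to0$, and Fatou's lemma gives (\ref{eq:swept}) as long as both exist. After one has disappeared, the continuous function $\Delta$ is the area inside the other, and it decreases.

\paragraph{Stability.}
{\it If $V(\gamma)\le M$ and $V(\gamma')\le M$, then}
\be
\sup_{t\ge0}\Delta(t)\lesssim M\,d(\gamma,\gamma')^{2-p},
\label{eq:stab}
\ee
{\it with a constant that depends only on $p$.}

A homotopy of small area can be built with Young's device of removing points one at a time~\cite{Young}. Take $\epsilon>d(\gamma,\gamma')$ and parametrise the curves so that $|\gamma(\theta)-\gamma'(\theta)|\le\epsilon$. Deform both into inscribed polygons with the same parameter values. This sweeps an arbitrarily small area if the subdivision is fine enough.

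Suppose that the polygons have $n$ vertices. For some index $i$, the $p$-th powers of the lengths of the four edges at the two $i$-th vertices add up to at most $4M/n$. Removing these two vertices sweeps two triangles of total area at most $(2M/n)^{2/p}$. The new polygons are still inscribed, so the step can be repeated until $m$ vertices remain.

By H\"older's inequality the polygons now have length at most $M^{1/p}m^{1-1/p}$. They are within $\epsilon$ of each other, and I join them by linear interpolation. The total area is
\be
{\cal A}\lesssim M^{2/p}m^{1-2/p}+\epsilon\,M^{1/p}m^{1-1/p},
\ee
where the last term is absent if $m=1$. The choice $m=\lceil M\epsilon^{-p}\rceil$ gives ${\cal A}\lesssim M\epsilon^{2-p}$. The homotopy is Lipschitz and can be smoothed with an arbitrarily small change of area. Then (\ref{eq:swept}) yields (\ref{eq:stab}).

\paragraph{Evolution of a fractal wall.}
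{\it Let $\gamma^n$ have bounded roughness and converge for $d$ to a continuous loop $\gamma$, which may touch itself. Then the enclosed areas tend to a limit $A(\gamma)$. For $0<t<A(\gamma)/2\pi$ the curves $\gamma^n_t$ converge smoothly to Jordan curves $\gamma_t$ that solve} (\ref{eq:flow}) {\it and depend only on $\gamma$.}

By (\ref{eq:stab}), $\chi_{\gamma^n}(\cdot,t)$ is a Cauchy sequence in $L^1$, uniformly in $t$. Interlacing two approximating sequences shows that the limit depends only on $\gamma$. It is continuous in $\gamma$ on the closure of each set $\{V\le M\}$, hence measurable. It suffices now to find smooth limits along subsequences, since a smooth Jordan curve is determined by the region it encloses.

Assume $A(\gamma)>0$ and take a small $\tau>0$. As in~\cite{Lauer}, a length bound gives an integral curvature bound. Indeed, (\ref{eq:length}) and $\dot L=-J$ provide times $t_n\in[\tau/2,\tau]$ at which $J$ is bounded uniformly in $n$. From $\max\kappa^2\le J/L+2[J\oint(\partial_s\kappa)^2ds]^{1/2}$ and $JL\ge4\pi^2$,
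\be
\dot J=\oint\left[\kappa^4-2(\partial_s\kappa)^2\right]ds\le2J^3-\oint(\partial_s\kappa)^2ds .
\ee
So $J$ stays bounded during a time independent of $n$. At some instant of this interval $\oint(\partial_s\kappa)^2ds$ is bounded too, and hence so is $\max|\kappa|$. By (\ref{eq:basic}) and the maximum principle, the last bound persists for a further uniform time. A subsequence therefore converges smoothly, on an open subinterval of $(0,2\tau)$, to an immersed solution $X$.

This solution is embedded. Suppose that $X(s_1)=X(s_2)$ at some time, with $s_1\ne s_2$ modulo $L$. As the approximating curves are embedded, the two branches are locally ordered graphs in space-time. By the strong maximum principle they coincide near the contact. With the sign fixed by their relative orientation, consider the set of $s$ such that
\be
X(s_1+s)=X(s_2\pm s),\qquad T(s_1+s)=\pm T(s_2\pm s).
\ee
It is non-empty, closed and, by the same argument, open, so it is the whole line. With the minus sign, $s=(s_2-s_1)/2$ gives $T=-T$. With the plus sign, $X$ covers a closed curve several times, which is incompatible with its turning number $\pm1$.

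Continuous dependence now extends the smooth convergence up to the extinction time $A(\gamma)/2\pi$. Since $\tau$ was arbitrary, the statement is proved. For $t\ge A(\gamma)/2\pi$ I let $\gamma_t$ be empty.

One more remark will be needed. The limit $\gamma$ has finite $p$-variation with $p<2$, so its trace has zero area. Off the trace, winding numbers converge locally uniformly. Hence, if $A(\gamma)>0$, some fixed disc is enclosed by $\gamma^n$ for all large $n$.

\section{Initial morphologies}
\label{sec:initial}

From now on $2-\alpha/4<p<2$. The use of crossing probabilities to control the regularity of random curves is due to Aizenman and Burchard~\cite{AB}. Here I need a moment bound summed over the walls.

\paragraph{Traversals.}
{\it The number of pieces of wall that join the long sides of a $3a\times a$ rectangle $Q$, inside $Q$, has an exponential tail, uniformly in $a$.}

For bounded $a$ this number is bounded, so let $a$ be large. Draw $Q$ horizontally and order the traversals from left to right. The $j$-th one is determined by the spins on its left and by those adjacent to it. The adjacent spins on its right are all equal, say to $+$.

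Prolong $Q$ by $a$ at both ends, to a rectangle $Q'$. By (a), given the $j$-th traversal, the spins of $Q'$ on its right dominate those of the model in $Q'$ with $-$ boundary conditions. Apply (b) to the central $4a\times a/3$ strip. With probability at least $c_0$, a $+$ path joins the traversal to the right end of $Q$ and forbids any further one. The probability of more than $j$ traversals is thus at most $(1-c_0)^j$.

\paragraph{Total roughness.}
Let $z_\gamma$ be the centre of the smallest box with sides along the axes that contains $\gamma$. {\it Let $Z(D)$ be the sum of $V(\gamma)$ over the walls of $\Gamma^\delta$ with diameter in $(D,2D]$ and $z_\gamma$ in a given square of side $D$. Then, for all $D\ge\delta$,}
\be
\langle Z(D)^2\rangle^{1/2}\lesssim D^p .
\label{eq:Z}
\ee

By homogeneity one can take $\delta=1$. Let $N(\gamma,r)$ be the largest number of non-overlapping arcs of $\gamma$ with diameter larger than $r$. An inscribed polygon has at most $N(\gamma,r)$ edges of length in $(r,2r]$. Its edges of length at most one contribute at most $L(\gamma)$, and $L(\gamma)\lesssim N(\gamma,1)$ for a lattice wall. Therefore
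\be
V(\gamma)\lesssim\sum_{r=1,2,4,\dots}r^pN(\gamma,r).
\ee

The walls in question lie in a square of side $3D$. For each $r<2D$, cover it with $O(D^2/r^2)$ squares $S$ of side $a=r/5$. An arc of diameter larger than $r$ that starts in $S$ leaves the concentric square of side $3a$. It must traverse one of the four $3a\times a$ rectangles that frame $S$. The number $K_S$ of such traversals has a bounded fourth moment.

Moreover, $S$ contributes only on the event $E_S$ that it meets a wall of diameter larger than $D$. By (\ref{eq:circuit}), $P(E_S)\lesssim(r/D)^\alpha$. The Minkowski and H\"older inequalities give
\be
\langle Z(D)^2\rangle^{1/2}\lesssim\sum_{r<2D}r^p\sum_S\langle K_S^4\rangle^{1/4}P(E_S)^{1/4}
\lesssim\sum_{r<2D}r^p\left(\frac Dr\right)^{2-\alpha/4}.
\ee
The last sum runs over powers of two and is $\lesssim D^p$, by the choice of $p$.

Let $Z_k$ be the total roughness of the walls of $\Gamma^\delta$ that meet $B_k$ and have diameter larger than $1/k$. By (\ref{eq:circuit}), these walls lie in a large fixed disc with high probability. Then (\ref{eq:Z}) shows that {\it each $Z_k$ is tight as $\delta\to0$}.

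\paragraph{Gaps between nested walls.}
{\it Let $G(x,r,r')$ be the smallest difference between the areas enclosed by two walls of $\Gamma^\delta$ that lie in $B(x,r')$ and enclose $B(x,r)$, with $G=\infty$ if there are no two such walls. Then $1/G$ is tight as $\delta\to0$.}

The number of these walls is tight, since the $Z_k$ are. Condition on the $j$-th one from the outside, $\gamma$. This involves only the spins outside $\gamma$ and the adjacent layer inside it, which is, say, $+$. Replace all the spins outside by $+$. By (a), the resulting configuration dominates the initial state.

Let $y$ be a point of $\gamma$ closest to $x$, and let $\delta\le\epsilon<r/2$. Except with probability $O((\epsilon/r)^\alpha)$, the modified configuration has a $+$ circuit around $B(y,\epsilon)$ inside $B(y,r/2)$. The next wall $\gamma'$ cannot cross this circuit, is too large to fit inside it, and does not enclose $y$. So $B(y,\epsilon)$ is exterior to $\gamma'$.

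The intersection of this disc with $B(x,|x-y|)$ is interior to $\gamma$ and has area at least $\epsilon^2$. Summing over $j\le j_0$,
\be
P(G<\epsilon^2)\le P(\mbox{there are more than $j_0$ walls})+j_0\,O((\epsilon/r)^\alpha).
\ee
Taking $j_0$ large and then $\epsilon$ small proves the claim.

\section{The limiting pattern}
\label{sec:limit}

I now prove (i). Equation (\ref{eq:flow}) is invariant under $(x,t)\mapsto(bx,b^2t)$. The pattern at time $b^2t$, shrunk by $b$, is therefore the evolution of $\Gamma^\delta$ up to time $t$, with $\delta=1/b$.

Take any sequence $\delta\to0$. Along a subsequence, $\Gamma^\delta$, the $Z_k$ and the variables $1/G$ with rational arguments converge jointly in law. By Skorokhod's theorem they can be coupled so as to converge almost surely. In this coupling, the walls that meet $B_k$ and have diameter larger than $1/k$ are bounded in number, size and roughness.

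Each loop $\gamma$ of $\Gamma$ is thus a limit of walls with bounded roughness, and Section~\ref{sec:rough} defines $\gamma_t$. Let $\Gamma_t$ be the family of these curves. It is a function of $\Gamma$ alone, so its law does not depend on the subsequence. The construction commutes with Euclidean motions and with $(x,t)\mapsto(bx,b^2t)$, and the stated invariances follow from those of $\Gamma$.

Fix $t>0$. Almost surely no loop has $A(\gamma)=2\pi t$. This holds for almost every $t$ because $\Gamma$ is countable, and then for every $t$ by dilation invariance. For the same reason, almost surely no loop has a prescribed diameter.

A wall present in $B_r$ at time $t$ initially had diameter larger than $\sqrt t$ and, by locality, met the closure of $B_{r+\sqrt{2t}}$. Only finitely many loops of $\Gamma$ are concerned. Every such wall eventually approximates one of them. At time $t$ it converges smoothly to $\gamma_t$ if $A(\gamma)>2\pi t$, and it has disappeared otherwise.

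It remains to show that the limits are disjoint and that each is reached only once. Suppose that two sequences of distinct walls have limits that meet at time $t$. The approximating walls are disjoint, so the strong maximum principle forces the two limits to coincide. The walls are then nested. Their areas decrease at the same rate, so the difference of their initial areas tends to zero. Initially they lie in a fixed disc and, by the last remark of Section~\ref{sec:rough}, enclose a fixed disc. This contradicts the boundedness of one of the variables $1/G$, and (i) is proved.

\section{Growth law}
\label{sec:growth}

Let $\varphi\ge0$ be a continuous function of unit integral supported in a unit square. By translation invariance, the mean wall length per unit area is unchanged if the length of each evolved wall is placed at the point $z_\gamma$. Take $\delta=t^{-1/2}\le1$. Walls of $\Gamma^\delta$ with diameter at most one do not survive until time one, so
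\be
\sqrt t\;\ell(t)=\sum_{D=1,2,4,\dots}\langle Y_D\rangle,\qquad
Y_D=\sum_{D<{\rm diam}\,\gamma\le2D}\varphi(z_\gamma)\,L(\gamma_1),
\label{eq:sum}
\ee
where $\gamma$ runs over $\Gamma^\delta$.

In the coupling of Section~\ref{sec:limit}, each $Y_D$ converges almost surely to the same quantity computed with $\Gamma$. By (\ref{eq:length}), $Y_D\lesssim Z(D)$. Its second moment is then bounded by (\ref{eq:Z}), and its mean converges too.

This mean does not change if $\varphi$ is replaced by $D^{-2}$ times the indicator of a square of side $D$. Hence, uniformly in $\delta$,
\be
\langle Y_D\rangle\le16\,D^{-2}\langle Z(D)\rangle\lesssim D^{p-2}.
\ee
Since $p<2$, the series (\ref{eq:sum}) converges uniformly: walls much larger than $\sqrt t$ carry a small part of the energy. It follows that $\sqrt t\,\ell(t)$ tends to the wall density $\rho$ of $\Gamma_1$, and that $\rho$ is finite.

For the lower bound, (\ref{eq:circuit}) gives a radius $r'$ such that, with probability at least $1/3$, circuits of both signs surround $B_2$ inside $B_{r'}$ in the rescaled configuration. A wall separates them. At time one it still encloses $B_{\sqrt2}$, so its length is at least $2\sqrt2\,\pi$. The density is thus bounded below uniformly in $\delta$, and (iii) is proved.

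\section{Correlations}

\paragraph{Scaling functions.}
Odd correlations vanish by symmetry. The relative sign of two initial spins is given by the parity of the number of walls that enclose just one of them. For even $n$, (\ref{eq:spin}) therefore becomes
\be
\prod_{i=1}^n\sigma(x_i,t_i)=\prod_\gamma(-1)^{\sum_i\chi_\gamma(x_i,t_i)}.
\label{eq:even}
\ee
The same formula defines the limiting field from $\Gamma$, up to a global sign that I choose at random.

A wall contributes only if it survives until $\min t_i$ and initially comes within $\sqrt{2\max t_i}$ of a disc containing all the $x_i$. Otherwise its $n$ indicators are equal. By Section~\ref{sec:limit} the contributing walls are finite in number and converge one by one. By translation invariance, $x_i$ almost surely does not lie on $\Gamma_{t_i}$. So (\ref{eq:even}) converges almost surely in the coupling and, being bounded, its mean converges.

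Letting $r'\to\infty$ in the circuit argument of Section~\ref{sec:growth} shows that the origin is almost surely enclosed by a wall of $\Gamma_1$. Its domain is bounded by finitely many smooth curves, each of which is a smooth limit of exactly one wall. The area and the perimeter then converge, which completes (ii).

\paragraph{Porod's law.}
By Sard's theorem and translation invariance, a fixed line is almost surely transverse to $\Gamma_1$. As the walls are disjoint, the intersections form a stationary point process without multiple points. By isotropy and Buffon's formula its intensity is $2\rho/\pi$.

Let $N_r$ be the number of intersections on a segment of length $r$. Korolyuk's theorem~\cite{DVJ} states that $P(N_r\ge1)=\langle N_r\rangle+o(r)$ for any such process of finite intensity. Consequently $P(N_r\ge2)=o(r)$, and $f(r)=\langle(-1)^{N_r}\rangle$ satisfies (\ref{eq:porod}).

\paragraph{Loss of memory.}
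Let $|x|\gg\sqrt t\ge1$ and $a=(|x|\sqrt t)^{1/2}$. In (\ref{eq:spin}), keep only the walls initially contained in $B(x,a)$. By locality and (\ref{eq:circuit}), this changes $\sigma(x,t)$ with probability $O((\sqrt t/a)^\alpha)$. The truncated variable is odd under spin reversal and depends only on the spins in or adjacent to that disc. Do the same at the origin. By mixing, the two truncated variables have correlation $O((a/|x|)^\alpha)$. Hence $|f(r)|\lesssim r^{-\alpha/2}$.

Finally, let $m_a$ be the average of the limiting field $\sigma(\cdot,1)$ over $B_a$. By translation invariance, $g(y)$ is the average of $\langle\sigma(x,y)\sigma(x,1)\rangle$ over $x\in B_a$. Replacing $\sigma(x,y)$ by $\sigma(0,y)$ gives
\be
|g(y)|\le\langle m_a^2\rangle^{1/2}+\sup_{r\le a}\left[1-f(r/\sqrt y)\right].
\ee
With $a=y^{1/4}$ both terms vanish as $y\to\infty$, the first by the decay of $f$ and the second by (\ref{eq:porod}). This proves (iv).

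\section{Wrap-up}

I have shown that planar curvature driven coarsening from the two states considered becomes exactly self-similar, with $R(t)=t^{1/2}$. The scaling state is the conformal loop ensemble evolved by curvature. The functions $f$ and $g$ and the amplitude $\rho$ are determined by that ensemble alone, although I have not computed them in closed form. The upper and lower bounds on $\sqrt t\,\ell(t)$ did not use the continuum limit (c).

The theorem concerns sharp walls that obey the Allen-Cahn law from the start. It does not cover Glauber dynamics or the Ginzburg-Landau equation with a finite wall width. There, walls can reconnect at early times while the system approaches critical percolation~\cite{BCCP}, and controlling that stage remains an open problem.

\end{document}
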